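\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SB}{\mathrm{SB}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\title{Cross ratios and the Ramsey problem for subspaces of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a real-valued Borel invariant of separable Banach spaces under quasi-isometry that takes every value of an interval on the subspaces of any space with an unconditional basis and no copy of $\ell_2$. It follows that every Banach space contains $\ell_2$, a hereditarily indecomposable subspace, or a continuum of subspaces no two of which are uniformly homeomorphic, and that Ramsey's theorem for isomorphism types of subspaces holds only in $\ell_2$-saturated spaces.
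\end{abstract}

\section{Introduction}

We study how much of Ramsey's theorem survives when the objects being coloured are the subspaces of a Banach space, taken up to isomorphism. Here subspaces are closed and infinite-dimensional.

The available substitute is W. T. Gowers' theorem on block sequences \cite{gowers}, whose conclusion provides a winning strategy in a game where one would have liked a monochromatic subspace. C. Rosendal gave an exact version of it \cite{exact} and an adversarial version for $G_{\delta\sigma}$ sets \cite{adversarial}, which N. de Rancourt extended to all Borel sets \cite{rancourt}. It is also known why the games appear. The approximate pigeonhole principle for unit vectors holds only in $c_0$-saturated spaces, by work of V. Milman, Gowers, E. Odell and T. Schlumprecht (see the introduction of \cite{rancourt}). However, this obstruction says nothing about isomorphic properties of subspaces, which are the ones that the theory is meant to detect. For example, the pigeonhole principle fails in $\ell_2$, although all its subspaces are isomorphic.

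For isomorphic properties, the basic result is due to R. Komorowski and N. Tomczak-Jaegermann \cite{kt,erratum}. A space with an unconditional basis and no copy of $\ell_2$ has a subspace without an unconditional basis, so two colours persist in all of its subspaces. R. Anisca \cite{anisca07} later found, in every such space, a subspace that has unconditional finite-dimensional decompositions but none of bounded dimension. Our main result is that a continuum of colours persist, that one colouring serves for all these spaces at once, and that the colour depends only on the large scale metric structure. We let $\SB$ denote the standard Borel space of separable infinite-dimensional real Banach spaces.

\begin{thm}\label{main}
There is a Borel function $c\colon\SB\to\R$, taking equal values on quasi-isometric spaces, with the following property. Suppose that $X$ has an unconditional basis and does not contain $\ell_2$, and let $\lambda\in[3,5]$. Then
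\begin{enumerate}
\item $X$ has a subspace $Y$ with $c(Y)=\lambda$;
\item in fact, there is a Borel map assigning to each $A\subseteq\N$ a subspace $Y_A\subseteq X$ with $c(Y_A)=\lambda$, so that $Y_A$ and $Y_B$ are isomorphic if $A\triangle B$ is finite and are not quasi-isometric otherwise.
\end{enumerate}
\end{thm}

Isomorphic, uniformly homeomorphic and coarsely equivalent spaces are all quasi-isometric. The interval $[3,5]$ has no significance, except that the colours will be cross ratios. By Gowers' dichotomy \cite{gowers}, every Banach space has a subspace that either has an unconditional basis or is hereditarily indecomposable (HI). So we obtain a trichotomy.

\begin{cor}\label{trichotomy}
Every infinite-dimensional real Banach space contains $\ell_2$, an HI subspace, or a continuum of pairwise non-quasi-isometric subspaces.
\end{cor}

We can also answer the question with which we began. By a \emph{colouring} of $X$ we mean a real-valued function on the subspaces of $X$ that is invariant under isomorphism.

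\begin{cor}\label{ramsey}
The following are equivalent for $X\in\SB$.
\begin{enumerate}
\item Every subspace of $X$ contains $\ell_2$.
\item For any colouring of $X$ and any subspace $Y$, there is $Z\subseteq Y$ all of whose subspaces have the same colour.
\item For any colouring of $X$ and any subspace $Y$, there is $Z\subseteq Y$ whose subspaces omit some colour in $[3,5]$.
\end{enumerate}
If $X$ has no HI subspace, it suffices to test (3) on the Borel colouring $c$.
\end{cor}

Theorem \ref{main} also bears on G. Godefroy's question of how many non-isomorphic subspaces a space must have. V. Ferenczi and Rosendal \cite{ergodic} call a space \emph{ergodic} if eventual equality of subsets of $\N$ is Borel reducible to isomorphism between its subspaces, and they conjectured that every separable non-Hilbertian space is ergodic. This was proved by Ferenczi for spaces without minimal subspaces \cite{ferenczi}, by Anisca for asymptotically Hilbertian spaces \cite{anisca10}, and by W. Cuellar Carrera for spaces failing some type $p<2$ or some cotype $q>2$ \cite{cuellar}; see \cite{local} for further results. These theorems leave aside the minimal spaces of type $2-\eps$ and cotype $2+\eps$. Apart from those embedding in $\ell_2$, such spaces are covered by part (2), which moreover applies to uniform homeomorphism and coarse equivalence. Part (1) is information of a different kind, since it supplies concrete invariants that can be prescribed inside every subspace.

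The subspaces that we use are spanned by $2$-dimensional blocks. In each block there are four exceptional lines, along which one of four competing norms vanishes. Constructions of this type go back to T. Ketonen \cite{ketonen}, A. Borzyszkowski \cite{borzyszkowski} and \cite{kt}. Section \ref{systems} adapts the nested partitions and summable weights of \cite{kt}, and the use there of Krivine's theorem is suggested by a remark in \cite{erratum}. Anisca \cite{anisca03} used related subspaces to distinguish a space from its complex conjugate. The new point, proved in Section \ref{cross}, is that \emph{the cross ratio of the four lines can be read off from the Banach space}, even when the spaces being compared are built from unrelated norms. The passage to nonlinear maps follows the differentiation method of \cite{hm,jms}. The linear part of the argument works over $\mathbb C$ and gives the following.

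\begin{thm}\label{conjugate}
Every complex Banach space with an unconditional basis and no copy of $\ell_2$ has a subspace that is not isomorphic to its complex conjugate.
\end{thm}

Our results have two limits. They say nothing about the number of subspaces of an $\ell_2$-saturated space. Also, in an HI space, the colouring that refutes (3) of Corollary \ref{ramsey} comes from the axiom of choice, and we have not been able to make it Borel.

\begin{prob}
Does every HI space have a subspace $Y$ with a Borel colouring that is non-constant on the subspaces of each $Z\subseteq Y$?
\end{prob}

\section{Notation}

In Sections \ref{systems} and \ref{cross}, the scalar field $\K$ is $\R$ or $\mathbb C$. Afterwards it is $\R$. The $\ell_p$-norm of a finitely supported family of scalars $a$ is denoted by $|a|_p$, and $\ell_\infty$ is to be read as $c_0$. A basis, not necessarily normalised, is \emph{$1$-unconditional} if multiplying the coordinates by scalars of modulus at most $1$ does not increase the norm. We write $\EE$ for the average over all choices of signs $\eps_k=\pm1$ and use Khintchine's inequality in the form
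$$
\Big(\sum_k|a_k|^2\Big)^{1/2}\leqslant\sqrt3\;\EE\Big|\sum_k\eps_ka_k\Big|.
$$

Spaces $Z$ and $Z'$ are \emph{quasi-isometric} if there are $L\geqslant1$ and maps $f\colon Z\to Z'$ and $g\colon Z'\to Z$ such that
\begin{equation}\label{qi}
\|f(x)-f(y)\|\leqslant L\|x-y\|+L\quad\text{and}\quad\|g(f(x))-x\|\leqslant L
\end{equation}
for all $x,y\in Z$, and likewise with $f$ and $g$ interchanged. We identify $\SB$ with the set of subspaces of $C[0,1]$, equipped with the Effros Borel structure.

Suppose that $Z\neq0$ is a Banach space, $E$ is finite-dimensional and $W$ is an operator on $E$. We set
$$
\nu_Z(W)=\inf\Big\{\sum_\alpha\|V^\alpha\|\,\|U^\alpha\|\;\Big|\;W=\sum_\alpha V^\alpha U^\alpha\Big\},
$$
where the sums are finite, $U^\alpha\colon E\to Z$ and $V^\alpha\colon Z\to E$. This is a norm on the operators on $E$. We abbreviate $\nu_Z(\mathrm{id}_E)$ to $\nu_Z(E)$, which is a form of the weak factorisation constant of \cite{weak}. Note that $\nu_Z(E)\leqslant1$ when $E$ is $1$-complemented in $Z$.

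Besides Dvoretzky's theorem and Gowers' dichotomy, we use three results.
\begin{itemize}
\item (J.-L. Krivine \cite{krivine}) For every basic sequence there is $p\in[1,\infty]$ such that, for all $m$ and $\eps>0$, some block sequence of length $m$ is $(1+\eps)$-equivalent to the basis of $\ell_p^m$.
\item (J. Lindenstrauss, see \cite[Theorem 7.2]{bl}) If an $L$-Lipschitz map from a real Banach space into a finite-dimensional space is linear on a closed linear subspace, then it agrees there with a linear operator of norm at most $L$ defined on the whole space.
\item (Gowers and B. Maurey \cite{gm}) An HI space is isomorphic to none of its proper subspaces.
\end{itemize}

\section{Independent systems}\label{systems}

\begin{defi}
An \emph{$r$-system} on a non-empty countable set $\Omega$ is a Banach space $F$ with a $1$-unconditional basis $(f^i_k)$ indexed by $1\leqslant i\leqslant r$ and $k\in\Omega$. For finitely supported $a\in\K^\Omega$, put
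$$
N_i(a)=\Big\|\sum_ka_kf^i_k\Big\|\quad\text{and}\quad N_{\neq i}(a)=\sum_{l\neq i}N_l(a).
$$
A $4$-system on a finite set $\Omega$ is \emph{$D$-independent} if, for every covering $\Omega=\Omega_1\cup\ldots\cup\Omega_4$, there are $i$ and $a$ supported in $\Omega_i$ with $N_i(a)>D\,N_{\neq i}(a)$.
\end{defi}

The aim of this section is the following proposition.

\begin{prop}\label{existence}
Suppose that $X$ has an unconditional basis and does not contain $\ell_2$, and let $D_1,D_2,\ldots\geqslant1$. Then $X$ contains an isomorphic copy of a $4$-system on a disjoint union $\bigcup_n\Omega^n$ whose restriction to each $\Omega^n$ is $D_n$-independent.
\end{prop}

\begin{lemme}\label{blocks}
Under these assumptions, $X$ contains an isomorphic copy of a space with a normalised $1$-unconditional basis $(u_j)$ for which there are $p\in[1,\infty]$ and a partition of $\N$ into successive intervals $B_m$ of size $m$ such that
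\begin{enumerate}
\item[(a)] $\frac12|a|_p\leqslant\|\sum_ja_ju_j\|\leqslant2|a|_p$ whenever $a$ is supported in one $B_m$,
\item[(b)] no block sequence of $(u_j)$ is equivalent to the basis of $\ell_p$.
\end{enumerate}
\end{lemme}

\begin{proof}
Renorm $X$ so that its basis is $1$-unconditional. Krivine's theorem gives $p$ and a normalised block sequence satisfying (a). If (b) fails for it, then $X$ contains $\ell_p$ and hence, by Dvoretzky's theorem, $(\sum_m\oplus\ell_2^m)_{\ell_p}$. The natural basis of the latter space satisfies (a) with exponent $2$. It satisfies (b) with exponent $2$ because $X$ does not contain $\ell_2$.
\end{proof}

Fix such $(u_j)$, $p$ and $(B_m)$. The sets $A\subseteq\N$ with $\sup_m|A\cap B_m|<\infty$ form a proper ideal containing the finite sets. Let $\U$ be an ultrafilter disjoint from this ideal. Thus every $A\in\U$ has arbitrarily large subsets lying in a single $B_m$.

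\subsection*{The game $F_\U$}
We consider the following variant of the infinite asymptotic game of \cite{exact}, in which II must play an increasing sequence of integers.
$$
\begin{array}{cccccc}
{\bf I}&A_1\in\U&&A_2\in\U&&\ldots\\
{\bf II}&&j_1\in A_1&&j_2\in A_2&\ldots
\end{array}
$$
A strategy for I is a function $\sigma$ from the finite increasing sequences of integers to $\U$. Its \emph{outcomes} are the increasing sequences with $j_n\in\sigma(j_1,\ldots,j_{n-1})$ for all $n$. For finite $S\subseteq\N$, let $\sigma[S]\in\U$ be the intersection of the sets $\sigma(s)$ over all increasing sequences $s$ from $S$, including the empty one. If $S_1<S_2<\ldots$ are finite sets with $S_n\subseteq\sigma[S_1\cup\ldots\cup S_{n-1}]$, then every sequence in $\prod_nS_n$ is an outcome of $\sigma$.

Call $(j_1,\ldots,j_m)$ \emph{$C$-large} if $\|\sum_na_nu_{j_n}\|>C|a|_p$ for some $a\in\K^m$.

\begin{lemme}\label{game}
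Either
\begin{enumerate}
\item[(A)] for every $C$, I has a strategy all of whose outcomes have a $C$-large initial segment, or
\item[(B)] for some $C$, I has a strategy none of whose outcomes has a $C$-large initial segment.
\end{enumerate}
\end{lemme}

\begin{proof}
Fix $C$ and call a position $s$ good if, starting from $s$, I can force a $C$-large position. Every $C$-large position is good, and $s$ is good whenever $\{j\mid s^\frown j\text{ is good}\}\in\U$. So, if the empty position is not good, I can play the complements of these sets forever and avoid all $C$-large positions.
\end{proof}

Say that a finite $r$-system \emph{lies in} $A\subseteq\N$ if $f^i_k=w^i_ku_{j(i,k)}$, where the indices $j(i,k)$ are distinct elements of $A$ and the \emph{weights} $w^i_k$ belong to $(0,1]$.

Both claims below are proved by induction on $r$. In the inductive step, we take $r$-systems on disjoint sets $\Omega^1,\Omega^2,\ldots$ and add an $(r+1)$st row of vectors on $\Omega=\Omega^1\cup\ldots\cup\Omega^m$ for a suitable $m$. Given a covering $\Omega=\Omega_1\cup\ldots\cup\Omega_{r+1}$, one of two things then happens:
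\begin{enumerate}
\item[(i)] some $\Omega^n$ is covered by $\Omega_1,\ldots,\Omega_r$, or
\item[(ii)] $\Omega_{r+1}$ contains a point $k_n\in\Omega^n$ for every $n\leqslant m$.
\end{enumerate}
In case (ii), we identify $a\in\K^m$ with a vector supported on $\{k_1,\ldots,k_m\}$.

\begin{claim}\label{caseA}
Assume (A). For all $r\geqslant0$, $D\geqslant1$, $0<w\leqslant1$ and $A\in\U$, there is an $r$-system lying in $A$, with weights at most $w$, such that for every covering $\Omega=\Omega_1\cup\ldots\cup\Omega_r$ there are $i$ and $a$ supported in $\Omega_i$ with
$$
N_i(a)>D\big(|a|_p+N_{\neq i}(a)\big).
$$
\end{claim}

\begin{proof}
For $r=0$, let $\Omega$ be a singleton. There are then no coverings to consider.

Suppose the claim holds for $r$, and let $\sigma$ be the strategy given by (A) for $C=D(r+1)/w$. For $n=1,2,\ldots$, we make two choices, each using only indices in $A$ larger than all those used before. First, take an $r$-system on a set $\Omega^n$ as in the claim, with parameters $3D$ and $2^{-n}w$. Secondly, take a set
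$$
S_n=\{j(r+1,k)\mid k\in\Omega^n\}\subseteq\sigma[S_1\cup\ldots\cup S_{n-1}]
$$
of size $|\Omega^n|$ inside one of the intervals of Lemma \ref{blocks}, and put $f^{r+1}_k=wu_{j(r+1,k)}$. Every sequence in $\prod_nS_n$ has a $C$-large initial segment. By compactness, there is $m$ such that all sequences in $\prod_{n\leqslant m}S_n$ are $C$-large.

In case (i), the system on $\Omega^n$ provides $i\leqslant r$ and $a$. As $N_{r+1}(a)\leqslant2|a|_p$ by (a), the inequality with constant $3D$ for the $r$-system implies the one with constant $D$ for the $(r+1)$-system. In case (ii), there is $a\in\K^m$ with $N_{r+1}(a)>wC|a|_p=D(r+1)|a|_p$. On the other hand, $N_l(a)\leqslant\sum_n2^{-n}|a_n|\leqslant|a|_p$ for each $l\leqslant r$. So we can take $i=r+1$.
\end{proof}

\begin{claim}\label{caseB}
Assume (B). For all $r\geqslant1$ and $D\geqslant1$, there is $\delta>0$ with the following property. For every $A\in\U$, there is an $r$-system lying in $A$ such that for every covering $\Omega=\Omega_1\cup\ldots\cup\Omega_r$ there are $i$ and $a$ supported in $\Omega_i$ with
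$$
N_i(a)>D\,N_{\neq i}(a)\quad\text{and}\quad N_i(a)\geqslant\delta|a|_p.
$$
\end{claim}

\begin{proof}
For $r=1$, a single vector of weight $1$ will do.

Suppose that $\delta_0\leqslant1$ works for $r$ and $2D$. Put $w=\delta_0/4D$ and $\delta=w/2$. Let $C$ and $\sigma$ be given by (B), and let $A\in\U$. For $n=1,2,\ldots$, take an $r$-system on a set $\Omega^n$, with parameters $2D$ and $\delta_0$, lying in $A\cap\sigma[S]$ and beyond $S$, where $S$ is the set of indices used by the previous systems.

Consider any $(k_n)\in\prod_n\Omega^n$. For each $l\leqslant r$, the sequence $(j(l,k_n))_n$ is an outcome of $\sigma$. So the block sequence $z_n=\sum_{l\leqslant r}u_{j(l,k_n)}$ satisfies $\|\sum_n a_nz_n\|\leqslant rC|a|_p$. By (b), it admits no lower $\ell_p$-estimate. Hence there is a finitely supported $a$ with
\begin{equation}\label{small}
\sum_{l\leqslant r}N_l(a)\leqslant r\Big\|\sum_na_nz_n\Big\|<\frac w{2D}|a|_p.
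\end{equation}
By compactness of $\prod_n\Omega^n$, there is $m$ such that $a$ can always be taken in $\K^m$. Now choose $|\Omega|$ unused indices $j(r+1,k)\in A$ inside a single interval of Lemma \ref{blocks}, and put $f^{r+1}_k=wu_{j(r+1,k)}$. Then
$$
\tfrac w2|a|_p\leqslant N_{r+1}(a)\leqslant2w|a|_p\qquad\text{for all }a\in\K^\Omega.
$$

In case (i), the system on $\Omega^n$ provides $i\leqslant r$ and $a$. We have $N_i(a)>2D\sum_{l\leqslant r,\,l\neq i}N_l(a)$ and $N_i(a)\geqslant\delta_0|a|_p\geqslant2DN_{r+1}(a)$. Averaging these gives the required inequality. In case (ii), take $i=r+1$ and $a$ as in \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Apply Claim \ref{caseA} or Claim \ref{caseB} repeatedly with $r=4$ and $D=D_n$, letting $A$ be the set of integers beyond all the indices used so far.
\end{proof}

\section{Cross ratios}\label{cross}

Let $\Pi=\{\lambda\in\K\mid|\lambda-4|\leqslant1\}$. For $\lambda\in\Pi$, define functionals on $\K^2$ by
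$$
\phi^\lambda_1(x,y)=x,\quad\phi^\lambda_2(x,y)=y,\quad\phi^\lambda_3(x,y)=x-y,\quad\phi^\lambda_4(x,y)=x-\lambda y.
$$
Their kernels are spanned by
$$
v^\lambda_1=(0,1),\quad v^\lambda_2=(1,0),\quad v^\lambda_3=(1,1),\quad v^\lambda_4=(\lambda,1),
$$
and $|\phi^\lambda_l(v^\lambda_i)|\leqslant5$ for all $i$ and $l$. These four lines have cross ratio $\lambda$. Reordering them replaces $\lambda$ by one of
$$
\lambda,\quad1-\lambda,\quad\frac1\lambda,\quad\frac1{1-\lambda},\quad\frac\lambda{\lambda-1},\quad\frac{\lambda-1}\lambda,
$$
and only the first of these lies in $\Pi$.

\begin{defi}
Let $F$ be a $4$-system on $\Omega$ and let $(\lambda_k)\in\Pi^\Omega$. Define $J_k\colon\K^2\to F$ by
$$
J_kv=\sum_{i=1}^4\phi_i^{\lambda_k}(v)f^i_k,
$$
and let $F[(\lambda_k)]$ be the closed span of the spaces $J_k(\K^2)$. If all $\lambda_k$ equal $\lambda$, we write $F[\lambda]$.
\end{defi}

The spaces $J_k(\K^2)$ form a $1$-unconditional decomposition of $F[(\lambda_k)]$. For $\mu\in\Pi$, a functional $\xi$ on $\K^2$ and $u\in\K^2$, we set
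$$
\gamma_\mu(\xi,u)=\max\big\{|\xi(w)|\;\big|\;w\in\K^2\text{ and }|\phi^\mu_l(w)|\leqslant|\phi^\mu_l(u)|\text{ for }l=1,\ldots,4\big\}.
$$
This is positively homogeneous in both variables and is at least $|\xi(u)|$. When $\xi(u)=0$, it detects whether $u$ is close to one of the four exceptional lines. Norms on $\K^2$ below are Euclidean.

\begin{lemme}\label{plane}
For every $\eta>0$, there is $\kappa(\eta)\geqslant1$ such that, for all $\lambda,\mu\in\Pi$ with $|\lambda-\mu|\geqslant\eta$ and all linear maps $U,V\colon\K^2\to\K^2$,
$$
|\tr(VU)|\leqslant\kappa(\eta)\sum_{i=1}^4\gamma_\mu\big(\phi^\lambda_iV,\;Uv^\lambda_i\big).
$$
\end{lemme}

\begin{proof}
We first show that there is $\delta>0$, depending only on $\eta$, such that for all $\lambda,\mu,U$ as above there is $i$ with
\begin{equation}\label{far}
|\phi^\mu_l(Uv^\lambda_i)|\geqslant\delta\|\phi^\mu_lU\|\qquad\text{for }l=1,\ldots,4.
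\end{equation}
Otherwise, take counterexamples $\lambda_n,\mu_n,U_n$ for $\delta=1/n$. For each $i$, some $l=l(i)$ violates \eqref{far}, and in particular $\phi^{\mu_n}_{l(i)}U_n\neq0$. Passing to a subsequence, we may suppose that $l(i)$ does not depend on $n$, that $\lambda_n\to\lambda$ and $\mu_n\to\mu$, and that the unit functionals
$$
\psi_{i,n}=\phi^{\mu_n}_{l(i)}U_n\big/\|\phi^{\mu_n}_{l(i)}U_n\|
$$
converge to some $\psi_i$. Then $\psi_i(v_i^\lambda)=0$, so the $\psi_i$ are pairwise non-proportional. It follows that $i\mapsto l(i)$ is a permutation and that $U_n$ is invertible for large $n$. As $U_n$ maps $\ker\psi_{i,n}$ to $\ker\phi^{\mu_n}_{l(i)}$, these two quadruples of lines have the same cross ratio. In the limit, $\lambda$ is the cross ratio of the lines spanned by the $v^\mu_{l(i)}$. Thus $\lambda=\mu$, contradicting $|\lambda-\mu|\geqslant\eta$.

Now let $i$ satisfy \eqref{far} and put $W=VU$. For any unit vector $v$, the vector $w=\delta Uv$ is admissible in the definition of $\gamma_\mu(\phi^\lambda_iV,Uv^\lambda_i)$, whence
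$$
\gamma_\mu(\phi^\lambda_iV,Uv^\lambda_i)\geqslant\delta\|\phi^\lambda_iW\|.
$$
Moreover, $\gamma_\mu(\phi^\lambda_lV,Uv^\lambda_l)\geqslant|\phi^\lambda_l(Wv^\lambda_l)|$ for every $l$. The expression
$$
\|\phi^\lambda_iW\|+\sum_l|\phi^\lambda_l(Wv^\lambda_l)|
$$
is a norm in $W$. Indeed, if it vanishes, then $W$ has four distinct invariant lines and so is a scalar, and this scalar is $0$ since $\phi_i^\lambda W=0$. By compactness of $\Pi$, these norms dominate $|\tr W|$ with a uniform constant, and the lemma follows.
\end{proof}

The next lemma lets us add up the quantities $\gamma$ over all blocks. No cotype assumption is needed, because the blocks have bounded dimension.

\begin{lemme}\label{square}
Let $G$ be a $4$-system and $Z=G[(\mu_j)]$, with block maps $J'_j$. Suppose that $z_1,\ldots,z_n\in Z$ and $z^*_1,\ldots,z^*_n\in Z^*$. Write $z_k=\sum_jJ'_jz_{kj}$ and $\xi_{kj}=z^*_kJ'_j$. Then
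$$
\sum_k\sum_j\gamma_{\mu_j}(\xi_{kj},z_{kj})\leqslant6\,\max_\eps\Big\|\sum_k\eps_kz^*_k\Big\|\,\max_\eps\Big\|\sum_k\eps_kz_k\Big\|.
$$
\end{lemme}

\begin{proof}
We may let $j$ range over a finite set. Fix $j$ and write $\phi_l$ for $\phi^{\mu_j}_l$. Choose $w_{kj}\in\K^2$ with $|\phi_l(w_{kj})|\leqslant|\phi_l(z_{kj})|$ for all $l$ and $\xi_{kj}(w_{kj})=\gamma_{\mu_j}(\xi_{kj},z_{kj})$.

The matrix $M=\big(\xi_{kj}(w_{mj})\big)_{k,m}$ has rank at most $2$, so $\tr M\leqslant2\|M\|$, where $M$ acts on $\ell_2^n$. Pick a unit vector $t\in\ell_2^n$ with $|Mt|_2=\|M\|$ and put $w_j=\sum_mt_mw_{mj}$. Then
\begin{equation}\label{first}
\sum_k\gamma_{\mu_j}(\xi_{kj},z_{kj})\leqslant2\Big(\sum_k|\xi_{kj}(w_j)|^2\Big)^{1/2}\leqslant2\sqrt3\;\EE\Big|\sum_k\eps_k\xi_{kj}(w_j)\Big|.
\end{equation}
Also, by the Cauchy--Schwarz and Khintchine inequalities,
$$
|\phi_l(w_j)|\leqslant\Big(\sum_k|\phi_l(z_{kj})|^2\Big)^{1/2}\leqslant\sqrt3\;\EE\Big|\phi_l\Big(\sum_k\eps_kz_{kj}\Big)\Big|.
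$$
So, for any scalars $\theta_j$ of modulus $1$, the vector $\sum_j\theta_jJ'_jw_j\in Z$ is dominated coordinatewise in $G$ by $\sqrt3\,\EE|\sum_k\eps_kz_k|$. Its norm is therefore at most $\sqrt3\max_\eps\|\sum_k\eps_kz_k\|$. For each $\eps$, we can choose the $\theta_j$ so that
$$
\sum_j\Big|\sum_k\eps_k\xi_{kj}(w_j)\Big|=\Big(\sum_k\eps_kz_k^*\Big)\Big(\sum_j\theta_jJ'_jw_j\Big).
$$
Summing \eqref{first} over $j$ now gives the result.
\end{proof}

\begin{prop}\label{rigid}
Let $F$ be a $D$-independent system and $\lambda\in\Pi$. Suppose that $G$ is any $4$-system and $Z=G[(\mu_j)]$, where $|\mu_j-\lambda|\geqslant\eta$ for all $j$. Then
$$
\nu_Z\big(F[\lambda]\big)\geqslant\frac D{60\,\kappa(\eta)}.
$$
\end{prop}

\begin{proof}
Write $\kappa=\kappa(\eta)$, and let $J_k$ and $J'_j$ be the block maps of $F[\lambda]$ and $Z$. Suppose that the identity of $F[\lambda]$ equals $\sum_\alpha V^\alpha U^\alpha$, with $U^\alpha\colon F[\lambda]\to Z$ and $V^\alpha\colon Z\to F[\lambda]$. Define linear maps of $\K^2$ by
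$$
U^\alpha J_k=\sum_jJ'_jU^\alpha_{jk}\quad\text{and}\quad V^\alpha J'_j=\sum_kJ_kV^\alpha_{kj}.
$$
For each $k$, the sum $\sum_\alpha\sum_jV^\alpha_{kj}U^\alpha_{jk}$ is the identity of $\K^2$. Put
$$
q_k(i)=\sum_\alpha\sum_j\gamma_{\mu_j}\big(\phi^\lambda_iV^\alpha_{kj},\;U^\alpha_{jk}v^\lambda_i\big).
$$
Taking traces and using Lemma \ref{plane}, we get $2\leqslant\kappa\sum_iq_k(i)$. So the four sets $\Omega_i=\{k\mid q_k(i)\geqslant1/(2\kappa)\}$ cover $\Omega$. By independence, there are $i$ and $a$ supported in $\Omega_i$ with $N_i(a)>DN_{\neq i}(a)$, and we may assume that $a\geqslant0$.

Let $(f^i_k)^*$ denote the coordinate functionals of $F$. By $1$-unconditionality, there are $b_k\geqslant0$ such that $\sum_ka_kb_k=N_i(a)$ and $\|\sum_k\eps_kb_k(f^i_k)^*\|\leqslant1$ for all $\eps$. For fixed $\alpha$, we apply Lemma \ref{square} to
$$
z_k=a_kU^\alpha J_kv^\lambda_i\quad\text{and}\quad z^*_k=b_k(f^i_k)^*V^\alpha,
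$$
for which $z_{kj}=a_kU^\alpha_{jk}v^\lambda_i$ and $\xi_{kj}=b_k\phi^\lambda_iV^\alpha_{kj}$. We have $\|\sum_k\eps_kz_k^*\|\leqslant\|V^\alpha\|$. Since $\phi^\lambda_i(v^\lambda_i)=0$, we also have $\|\sum_k\eps_kz_k\|\leqslant5\|U^\alpha\|N_{\neq i}(a)$. Summing over $\alpha$, we find
$$
\frac{N_i(a)}{2\kappa}\leqslant\sum_ka_kb_kq_k(i)\leqslant30\,N_{\neq i}(a)\sum_\alpha\|V^\alpha\|\|U^\alpha\|\leqslant\frac{30N_i(a)}D\sum_\alpha\|V^\alpha\|\|U^\alpha\|.
$$
As $N_i(a)>0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conjugate}]
Let $F$ be given by Proposition \ref{existence} with $D_n=n$, and let $F_n$ be its restriction to $\Omega^n$. Put $\lambda=4+\sqrt{-1}$ and $Y=F[\lambda]$. Conjugation of the coordinates shows that the complex conjugate of $Y$ is isometric to $Z=F[\bar\lambda]$. Now $\nu_Y(F_n[\lambda])\leqslant1$ for all $n$, whereas $\nu_Z(F_n[\lambda])\to\infty$ by Proposition \ref{rigid}. So $Y$ and $Z$ are not isomorphic.
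\end{proof}

\section{Quasi-isometries}

From here on, the scalars are real. Let $E$ be finite-dimensional. For an operator $T\colon E\to Z$, let $\pi(T)$ be the infimum of $\sum\|e_i^*\|\|z_i\|$ over all representations $T=\sum e_i^*\otimes z_i$. Under trace duality, the dual of $\pi$ is the usual norm on the operators from $Z$ to $E$. So the norm dual to $\nu_Z$ is
\begin{equation}\label{dual}
\nu_Z^*(\tau)=\sup_{\|U\|,\|V\|\leqslant1}|\tr(\tau VU)|=\sup_{\|U\|\leqslant1}\pi(U\tau),
\end{equation}
where $\tau\colon E\to E$, $U\colon E\to Z$ and $V\colon Z\to E$.

\begin{prop}\label{coarse}
If $Z$ and $Z'$ are quasi-isometric with constant $L$, then $\nu_{Z'}(W)\leqslant L^2\nu_Z(W)$ for every operator $W$ on a finite-dimensional space $E$.
\end{prop}

\begin{proof}
Let $f$ and $g$ be as in \eqref{qi}. It suffices to consider $W=VU$, where $U\colon E\to Z$ and $V\colon Z\to E$ have norm at most $1$, and to show that $|\tr(\tau W)|\leqslant L^2$ whenever $\nu^*_{Z'}(\tau)\leqslant1$. Let $\tilde Z$ be the ultrapower of $Z'$ along a free ultrafilter on $\N$. Limits in $n$ below are taken along this ultrafilter.

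We first check that
\begin{equation}\label{ultra}
\pi(T\tau)\leqslant\|T\|\qquad\text{for all }T\colon E\to\tilde Z.
\end{equation}
Represent $T$ by operators $T_n\colon E\to Z'$ with $\lim_n\|T_n\|=\|T\|$. By \eqref{dual}, $\pi(T_n\tau)\leqslant\|T_n\|$. Given $\eps>0$, fix unit vectors $e_1^*,\ldots,e_m^*\in E^*$ whose absolutely convex hull contains the ball of radius $(1+\eps)^{-1}$. We can then write $T_n\tau=\sum_ie_i^*\otimes z_{i,n}$ with $\sum_i\|z_{i,n}\|\leqslant(1+\eps)(\|T_n\|+\eps)$. Passing to the ultrapower and letting $\eps\to0$ proves \eqref{ultra}.

Define $\tilde f\colon E\to\tilde Z$ and $\tilde g\colon\tilde Z\to E$ by
$$
\tilde f(x)=\big(f(nUx)/n\big)_n\quad\text{and}\quad\tilde g\big((z_n)_n\big)=\lim_nVg(nz_n)/n.
$$
These maps are $L$-Lipschitz and $\tilde g\circ\tilde f=W$. Let $f_\rho$ be the convolution of $\tilde f$ with a smooth probability density supported in the ball of radius $\rho$. Then $f_\rho$ is smooth and $L$-Lipschitz, and $h=\tilde g\circ f_\rho$ is a Lipschitz map of $E$ with $\|h(x)-Wx\|\leqslant L^2\rho$ for all $x$.

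Suppose that $h$ is differentiable at $x$, and put $T=f_\rho'(x)$. The map $H\colon\tilde Z\to E$ given by
$$
H(z)=\lim_nn\Big(\tilde g\big(f_\rho(x)+z/n\big)-\tilde g\big(f_\rho(x)\big)\Big)
$$
is $L$-Lipschitz and satisfies $H\circ T=h'(x)$. So it is linear on $T(E)$. By Lindenstrauss' theorem, $h'(x)=ST$ for a linear $S\colon\tilde Z\to E$ with $\|S\|\leqslant L$. Hence, by \eqref{ultra},
$$
|\tr(\tau h'(x))|=|\tr(ST\tau)|\leqslant\|S\|\,\pi(T\tau)\leqslant L^2.
$$

This holds for almost every $x$, and so also holds for the average $W_\rho$ of $h'(x)$ over the unit cube of a fixed basis $(e_i)$ of $E$. But $W_\rho e_i$ is the average of $h(x+e_i)-h(x)$ over a face of the cube, and so lies within $2L^2\rho$ of $We_i$. Letting $\rho\to0$ finishes the proof.
\end{proof}

\section{Proof of the main theorem}

Now $\Pi=[3,5]$. For $Z\in\SB$ and positive integers $D$ and $K$, let
$$
\Lambda_Z(D,K)=\big\{\lambda\in\Pi\;\big|\;\nu_Z(F[\lambda])<K\text{ for some $D$-independent system }F\big\}.
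$$
With the convention that $\sup\emptyset=0$, we define
$$
c(Z)=\sup_K\,\inf_D\,\sup\Lambda_Z(D,K).
$$

\begin{lemme}\label{borel}
The function $c$ is Borel and takes equal values on quasi-isometric spaces.
\end{lemme}

\begin{proof}
If $Z$ and $Z'$ are quasi-isometric, with an integer constant $L$, then Proposition \ref{coarse} gives $\Lambda_Z(D,K)\subseteq\Lambda_{Z'}(D,L^2K)$. So $c(Z)\leqslant c(Z')$, and equality follows by symmetry.

Next fix $E$, of dimension $d$. We show that $Z\mapsto\nu_Z(E)$ is Borel. By the Kuratowski--Ryll-Nardzewski theorem, there are Borel maps $s_n\colon\SB\to C[0,1]$ such that $\{s_n(Z)\}_n$ is a dense subset of $Z$. Since $\pi\leqslant d\|\cdot\|$, for $T\colon E\to Z$ we have
$$
\pi(T)=\inf\Big(\sum_i\|e_i^*\|\|z_i\|+d\,\Big\|T-\sum_ie_i^*\otimes z_i\Big\|\Big),
$$
where the $e_i^*$ range over a fixed countable dense subset of $E^*$ and the $z_i$ over the $s_n(Z)$. Also, by \eqref{dual}, $\nu_Z^*(\tau)$ is the supremum of $\pi(U\tau)/\|U\|$ over the non-zero $U$ that send a fixed basis of $E$ into $\{s_n(Z)\}_n$. So $Z\mapsto\nu^*_Z(\tau)$ is Borel. Finally, $\nu_Z(E)$ is the supremum of $\tr(\tau)/\nu_Z^*(\tau)$ over the non-zero rational matrices $\tau$.

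For a fixed finite $\Omega$, a $4$-system is a norm on $\R^{4|\Omega|}$. So the pairs $(F,\lambda)$ form a separable metric space, under uniform convergence of norms on the unit cube. In this space, $D$-independence is an open condition and $\nu_Z(F[\lambda])$ is continuous for each $Z$. Thus, in computing $\sup\Lambda_Z(D,K)$, we may restrict $(F,\lambda)$ to a countable set that does not depend on $Z$. It follows that $c$ is Borel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{borel}, it remains to prove (2). Choose distinct $\lambda_n\in\Pi\setminus\{\lambda\}$ converging to $\lambda$, and let $\eta_n>0$ be the distance from $\lambda_n$ to $\{\lambda\}\cup\{\lambda_m\mid m\neq n\}$. Apply Proposition \ref{existence} with $D_n=60\kappa(\eta_n)n$. This gives a $4$-system $F$, which we identify with a subspace of $X$ under an equivalent norm. Let $F_n$ be its restriction to $\Omega^n$.

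For $A\subseteq\N$, let $Y_A=F[(\mu_k)]$, where, for $k\in\Omega^n$,
$$
\mu_k=\lambda_n\ \text{ if }n\in A\qquad\text{and}\qquad\mu_k=\lambda\ \text{ if }n\notin A.
$$
For each open $O\subseteq X$, the set of $A$ for which $Y_A$ meets $O$ is open. So $A\mapsto Y_A$ is Borel.

If $A\triangle B$ is finite, then $Y_A$ and $Y_B$ have a common subspace of the same finite codimension in each, and hence are isomorphic. Otherwise, we may suppose that $A\setminus B$ is infinite. For $n\in A\setminus B$, the space $F_n[\lambda_n]$ is $1$-complemented in $Y_A$, while all the parameters of $Y_B$ are at distance at least $\eta_n$ from $\lambda_n$. So, by Proposition \ref{rigid},
$$
\nu_{Y_A}\big(F_n[\lambda_n]\big)\leqslant1\quad\text{and}\quad\nu_{Y_B}\big(F_n[\lambda_n]\big)\geqslant n.
$$
By Proposition \ref{coarse}, $Y_A$ and $Y_B$ are not quasi-isometric.

Lastly, we compute $c(Y_A)$. For $n\geqslant D$, the system $F_n$ is $D$-independent, and either $F_n[\lambda_n]$ or $F_n[\lambda]$ is $1$-complemented in $Y_A$. Hence $\sup\Lambda_{Y_A}(D,2)\geqslant\lambda$ for every $D$, and $c(Y_A)\geqslant\lambda$.

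Conversely, let $\eta>0$. Removing finitely many elements from $A$ does not change $c(Y_A)$, so we may suppose that all the parameters of $Y_A$ are within $\eta$ of $\lambda$. If $D>60\kappa(\eta)K$, Proposition \ref{rigid} shows that $\Lambda_{Y_A}(D,K)$ contains no point above $\lambda+2\eta$. Thus $c(Y_A)\leqslant\lambda+2\eta$. As $\eta$ is arbitrary, $c(Y_A)=\lambda$.
\end{proof}

Corollary \ref{trichotomy} follows at once from Theorem \ref{main} and Gowers' dichotomy.

\begin{proof}[Proof of Corollary \ref{ramsey}]
Since all subspaces of $\ell_2$ are isomorphic, (1) implies (2), and clearly (2) implies (3). So suppose that $Y\subseteq X$ does not contain $\ell_2$.

If $X$ has no HI subspace, then every $Z\subseteq Y$ has a subspace with an unconditional basis. By Theorem \ref{main}, $Z$ then has subspaces of every colour in $[3,5]$. So (3) fails for $c$.

In general, every $Z\subseteq Y$ has a continuum of pairwise non-isomorphic subspaces. If $Z$ has a subspace with an unconditional basis, this follows from Theorem \ref{main}. Otherwise $Z$ contains an HI space with a basis $(e_n)$. Letting $A$ run through a chain of continuum many infinite subsets of $\N$, the spaces $[e_n]_{n\in A}$ are pairwise non-isomorphic by the theorem of Gowers and Maurey.

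Now enumerate the pairs $(Z,\lambda)$, with $Z\subseteq Y$ and $\lambda\in[3,5]$, in order type the cardinal $2^{\aleph_0}$. At the stage $(Z,\lambda)$, fewer than $2^{\aleph_0}$ isomorphism types have been coloured. So we can pick a subspace of $Z$ of a new type and give that type the colour $\lambda$. Give all remaining types the colour $0$. The resulting colouring refutes (3).
\end{proof}

\end{document}
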